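\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\Ab}{\overline{A}}
\newcommand{\Eb}{\overline{E}}
\newcommand{\Pb}{\overline{P}}
\newcommand{\Tb}{\overline{\mathcal{T}}}
\newcommand{\Th}{\overline{\Theta}}
\newcommand{\ob}{\overline{\omega}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\widehat{\mathrm{vol}}}
\newcommand{\Frob}{\mathrm{Frob}}
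\newcommand{\pr}[1]{\langle #1\rangle}

\begin{document}

\title{Points on Shimura curves rational over\\ varying number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $B$ run through the rational indefinite quaternion algebras whose discriminant $D$ has two prime factors congruent to $1$ modulo $12$, a family of density one. We prove that over $100\%$ of imaginary quadratic fields, none of the associated Shimura curves $M^B$ has a rational point. This comes from a result valid in every degree $d$: when $D$ is large, the points of degree $\leq d$ on $M^B$ have height at most $D^{1+\eps}$, apart from one isogeny class and its conjugates, and there are at most $\exp(D^{\eps})$ of them.

The main tool is a Vojta inequality which requires no gap between the heights of the two points. In its proof, a bound for spherical codes takes the place of Dyson's lemma.
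\end{abstract}

\noindent
{\bf keywords:} rational points, Shimura curves, QM-abelian surfaces, heights

\section{Introduction}

Mazur \cite{Ma} showed that the modular curve $X_0(p)$ has no non-cuspidal $\Q$-rational point for primes $p>163$. Momose \cite{Mo} obtained a bound over each quadratic field other than the imaginary ones of class number one. His bound varies with the field. Once CM points are set aside, one expects more:
\begin{description}
\item
\textit{The level beyond which rational points disappear should depend only on the degree of the field.}
\end{description}

We study this for Shimura curves. Let
\begin{itemize}
\item $B$: an indefinite quaternion division algebra over $\Q$, of discriminant $D=d(B)$,
\item $\cO$: a maximal order of $B$,
\item $M^B$: the coarse moduli curve over $\Q$ of abelian surfaces with an action of $\cO$.
\end{itemize}
The curve $M^B$ has no real point \cite{Sh}, so the first fields to consider are imaginary quadratic. For such a field $k$ of class number $>1$, Jordan \cite{J} (when $k$ splits $B$) and Arai \cite{A} (in general) proved that $M^B(k)=\emptyset$ unless $d(B)$ lies in a finite set $D(k)$. This set is built from the class group of $k$. A conjecture attributed to Coleman (see \cite{BFGR}) predicts that one finite set works for all these fields, and more generally that $d(B)$ is bounded in terms of the degree of any non-CM point of $M^B$.

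We call $B$ \textit{admissible} if $d(B)$ has at least two prime factors congruent to $1$ modulo $12$. Ordered by discriminant, $100\%$ of the algebras $B$ are admissible. For them we remove the dependence on $k$, outside a set of fields of density zero.

\begin{thm}\label{main}
There is a set of imaginary quadratic fields, of density one when ordered by discriminant, such that $M^B(k)=\emptyset$ for every $k$ in this set and every admissible $B$.
\end{thm}

We deduce this from a statement in arbitrary degree.

\begin{thm}\label{main2}
Let $d\geq 2$ and $\eps>0$. There is a set $\cR$ of positive integers, with
$$\sharp(\cR\cap[1,Y])\ll Y^{\eps}\quad\text{and}\quad\sum_{R\in\cR}\frac1R<\eps,$$
such that the following holds. Call a number field $K$ {\rm unexceptional} if no element of $\cR$ divides its discriminant $\Delta_K$. Consider the pairs $(B,x)$, where $B$ is admissible and $x$ is a non-CM point of $M^B$ whose field $K=\Q(x)$ is unexceptional of degree $\leq d$.
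\begin{enumerate}[\upshape (1)]
\item Every such pair satisfies $d(B)\ll(\log|\Delta_K|)^{A}$, where $A$ depends only on $d,\eps$.
\item There is a constant $D_0(d)$ such that the total number of such pairs with $d(B)\geq D_0(d)$ and $|\Delta_K|\leq X$ is $O\bigl(\exp((\log X)^{\eps})\bigr)$.
\end{enumerate}
\end{thm}

The theorem is unconditional. Under the generalized Riemann hypothesis one can take $\cR=\emptyset$. Its proof rests on the next result, which involves no condition on the fields.

\begin{thm}\label{main3}
Let $d\geq 2$ and $\eps>0$. Let $B$ be admissible, with $D$ sufficiently large in terms of $d,\eps$.
\begin{enumerate}[\upshape (1)]
\item Let $x,y\in M^B(\Qb)$ have degree $\leq d$. If the abelian surfaces $A_x,A_y$ both have stable Faltings height $\geq D^{1+\eps}$, then $A_x$ is isogenous to a Galois conjugate of $A_y$.
\item The curve $M^B$ has at most $\exp(D^{\eps})$ points of degree $\leq d$.
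\end{enumerate}
\end{thm}

These theorems do not prove Coleman's conjecture for $M^B$. It predicts that all the points in Theorem \ref{main3}(2) are CM, and it also covers the non-admissible algebras.

The closest earlier results known to us are the following. Assuming Brumer's conjecture, Parent \cite{P} bounded by $O(p^5\log p)$ the heights of the quadratic points of $X_0(p)$ that do not come from $X_0^+(p)(\Q)$, using quotients of rank zero. Quotients of rank one were used for modular curves by Dogra and Le Fourn \cite{DL}, in a $p$-adic method. The uniform Mordell--Lang theorem \cite{GGK} bounds the number of points of small degree by $c(g)^{1+\mathrm{rank}}$, and here the genus $g$ is $D^{1+o(1)}$.

In \S\ref{sec:exc} we define $\cR$, and reduce everything to Theorems \ref{main2}(1) and \ref{main3}. The former is proved in \S\ref{sec:isog}, by combining the isogeny characters and the transfer map of \cite{J}, \cite{A} with a lemma of Faltings. The latter is proved in \S\ref{sec:large},\ref{sec:small}, after preparations in \S\ref{sec:heights},\ref{sec:vojta}.

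The idea is as follows. Many Hecke eigenspaces of the Mordell--Weil group of the Jacobian are lines. Hence some real Hecke operator makes the traces of two given points far from orthogonal. This contradicts an inequality in the style of Mumford \cite{Mu} and Vojta \cite{V}. Vojta's method needs two very different heights, in order to bound the vanishing of an auxiliary section. We avoid this by perturbing the line bundle at random in the N\'eron--Severi group of $M^B\times M^B$, which has large rank. Each curve on this surface forbids a spherical cap of perturbations, and the caps cover almost none of the sphere. The link between curves on a surface and spherical codes was used by Chinburg and Stover \cite{CS} to count negative curves.

\subsection*{Notation}

From now on $B$ is admissible, $d$ is fixed, and $0<\eps<1/10$. Implied constants depend at most on $d,\eps$, and $o(1)$ refers to $D\to\infty$.
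\begin{itemize}
\item $M:=M^B$, and $J$: its Jacobian,
\item $g=1+\varphi(D)/12$: the genus of $M$,
\item $\Qb$: the algebraic closure of $\Q$ in $\C$, and $\G_K:=\mathrm{Gal}(\Qb/K)$,
\item $B_q:=B\otimes_{\Q}\Q_q$,
\item $\omega(D)$: the number of prime factors of $D$, so that $2^{\omega(D)}=D^{o(1)}$,
\item $f=\sum a_n(f)q^n$: a normalized newform of weight $2$ for $\Gamma_0(D)$.
\end{itemize}
Since $B$ is admissible, $M(\C)$ is the quotient of the upper half plane by a torsion-free group. Its injectivity radius is $\gg1$, because the traces in this group are integers. The first positive eigenvalue of its Laplacian satisfies $\lambda_1\geq 975/4096$, by \cite{KS} and the Jacquet--Langlands correspondence. Its gonality is at least $\lambda_1(g-1)/2$ (see \cite{Ab}).

\section{Exceptional sets}\label{sec:exc}

We use the following consequence of the Chebotarev theorem on average of Lemke Oliver and Smith \cite[\S1]{LS}. For $n\geq2$ and $\delta>0$ there is $A_0$ with the following property. All but $O(Y^{\delta})$ of the Galois extensions $L\neq\Q$ of $\Q$ with $[L:\Q]\leq n$ and $|\Delta_L|\leq Y$ satisfy
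\begin{equation}\label{cheb}
\Bigl|\sum_{l\leq y,\ l\nmid\Delta_L}\chi(\Frob_l)\Bigr|\leq\frac{y}{(\log y)^2}
\qquad\text{for all } y\geq(\log|\Delta_L|)^{A_0}
\end{equation}
and all faithful irreducible characters $\chi$ of $\mathrm{Gal}(L/\Q)$. Here $l$ runs through primes.

We take the integer $n=n(d)$ specified in \S\ref{sec:isog}, and $\delta=\eps/n$. Let
\begin{itemize}
\item $R(L)$: the product of the odd primes dividing $\Delta_L$,
\item $\cR$: the set of integers $R(L)>R_0$, where $L$ is Galois of degree $\leq n$ and violates (\ref{cheb}).
\end{itemize}
Since $|\Delta_L|\ll R(L)^n$, we have $\sharp(\cR\cap[1,Y])\ll Y^{\eps}$. We fix $R_0$ so large that $\sum_{R\in\cR}1/R<\eps$. Only finitely many $L$ have $R(L)\leq R_0$. By the usual Chebotarev theorem they satisfy (\ref{cheb}) with a larger exponent $A_1\geq\max(A_0,2)$. Under the generalized Riemann hypothesis every $L$ satisfies (\ref{cheb}) for a suitable $A_0$, and then $\cR=\emptyset$.

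\begin{lem}\label{smallprime}
Let $K$ be unexceptional, and let $L/\Q$ be Galois of degree $\leq n$ and unramified outside $2\Delta_K$. Every conjugacy class of $\mathrm{Gal}(L/\Q)$ contains $\Frob_l$ for a prime $l$ with
\begin{equation}\label{small}
l\nmid 2D\Delta_K,\qquad l\ll(\log|D\Delta_K|)^{A_1}.
\end{equation}
\end{lem}

\begin{proof}
A non-trivial irreducible character is faithful for some Galois subfield $L'$. Since $R(L')$ divides $\Delta_K$, the bound (\ref{cheb}) holds for $L'$ with exponent $A_1$. By orthogonality, each class contains $\gg y/\log y$ primes $l\leq y$, when $y$ is a large multiple of $(\log|D\Delta_K|)^{A_1}$. This exceeds the number of prime factors of $2D\Delta_K$.
\end{proof}

We now grant Theorems \ref{main2}(1) and \ref{main3}, and derive the other statements.

\begin{proof}[Proof of Theorem \ref{main2}(2)]
Let $D_0(d)$ be the threshold of Theorem \ref{main3} for the exponent $1/20$. Each curve with $D\geq D_0(d)$ has finitely many points of degree $\leq d$. Only the discriminants $D\ll(\log X)^A$ contribute. All but boundedly many of them contribute at most $\exp(D^{\eps/2A})$ points each.
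\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $d=2$. At most $\eps X$ imaginary quadratic fields with $|\Delta_k|\leq X$ are exceptional. A point of $M^B(k)$ generates $k$, and it can be CM only if $k$ has class number one. An admissible curve has $g-1\geq36$, hence gonality $>4$, hence finitely many quadratic points \cite{HS}. Thus the CM points and the curves with $D<D_0(2)$ account for finitely many fields. By Theorem \ref{main2}(2), the other points account for $o(X)$ unexceptional fields. Finally, $\eps$ is arbitrary.
\end{proof}

\section{Isogeny characters}\label{sec:isog}

In this section we prove Theorem \ref{main2}(1). Fix a pair $(B,x)$ as in that theorem, and let
\begin{itemize}
\item $K'$: the Galois closure of $K=\Q(x)$,
\item $H$: the group of $\sigma\in\G_{\Q}$ such that $A_x^{\sigma}$ is $\cO$-linearly isogenous to $A_x$,
\item $\tau_1,\dots,\tau_t$: representatives of $\G_{\Q}/H$,
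\item $e:=2\cdot d!$.
\end{itemize}
Then $H\supseteq\G_K$. For $\sigma\in H$, composing $\sigma$ with an $\cO$-linear isogeny $A_x^{\sigma}\to A_x$ gives a $B$-linear automorphism of the Tate module $V_qA_x$. It is unique up to $\Q^{\times}$, because $x$ is not CM. So for each prime $q$ we obtain a continuous homomorphism
$$r_q:H\longrightarrow B_q^{\times}/\Q_q^{\times}.$$

\begin{lem}\label{galois}
Let $v$ be a prime of $K$.
\begin{enumerate}[\upshape (1)]
\item If $v\nmid q$, then $r_q|_{\G_K}$ is unramified at $v$.
\item If $v\nmid D$, there is an integer $a$ with $a^2\leq4\mathrm{N}v$ such that, whenever $v\nmid q$, the class $r_q(\Frob_v)$ contains an element of reduced trace $a$ and reduced norm $\mathrm{N}v$.
\item The map $\sigma\mapsto(r_2(\tau_i^{-1}\sigma\tau_i))_i$ on $\G_{K'}$ has Zariski dense image in $\mathrm{PGL}_2^t$ over $\Qb_2$.
\end{enumerate}
\end{lem}

\begin{proof}
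The surface $A_x$ with its $\cO$-action has a model over every extension of $K$ that splits $B$, and it has potentially good reduction \cite{J}. Take a model over the maximal unramified extension of $K_v$. Inertia acts through $\cO$-linear automorphisms of finite order of the special fibre. Choose $p\mid D$ with $p\equiv1\bmod{12}$ and $v\nmid p$. Such an automorphism acts faithfully on $V_p$, as an element of $B_p$ whose reduced characteristic polynomial has integer coefficients. If it were not $\pm1$, it would generate $\Q(\sqrt{-1})\otimes\Q_p$ or $\Q(\sqrt{-3})\otimes\Q_p$. These algebras have zero divisors, and $B_p$ has none. This proves (1).

If $v\nmid D$, there is a model over $K_v$, and by the above a quadratic twist of it has good reduction. Its Frobenius endomorphism gives (2).

In (3), each projection has dense image by Ohta \cite{O}. If the image were not dense, Goursat's lemma would identify two of the projective representations. The corresponding Tate modules have the same determinant, so they would be isomorphic on an open subgroup. By Faltings \cite{F}, two of the surfaces $A_x^{\tau_i}$ would be isogenous. By the Skolem--Noether theorem the isogeny can be made $\cO$-linear, which is a contradiction.
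\end{proof}

For $p\mid D$, let $\nu_p:H\to\{\pm1\}$ be given by the parity of the valuation of the reduced norm of $r_p$. It is trivial on $\G_K$, so there are at most $d$ distinct characters $\nu_p$. If $\nu_p(\sigma)=1$, then $r_p(\sigma)$ contains a unit, with residue $u\in\F_{p^2}^{\times}$ say. Put
$$\theta_p(\sigma):=u^{p-1}.$$
This is a character of $\ker\nu_p$ of order dividing $p+1$, the projective form of Jordan's isogeny character. It is the reduction of the ratio of the two eigenvalues. If $\nu_p(\sigma)=-1$, then $\theta_p(\sigma^2)=1$.

Below we construct non-zero virtual characters $\Phi$ of $\G_{\Q}$. Each is a difference of traces of $2$-adic representations which are unramified outside $2\Delta_K$, and whose dimensions are at most some $n_1(d)$. Put $n(d):=2^{2n_1(d)^2}$. Faltings' lemma \cite[proof of Satz 5]{F} gives a Galois field of degree $\leq n(d)$, unramified outside $2\Delta_K$, such that $\Phi$ cannot vanish on a set of Frobenius elements meeting every conjugacy class of its Galois group. By Lemma \ref{smallprime}, we have $\Phi(\Frob_l)\neq0$ for a prime $l$ satisfying (\ref{small}).

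Fix a character $\nu$, and let $D_{\nu}$ be the product of the primes $p\mid D$ with $\nu_p=\nu$. We prove $D_{\nu}\ll l^{O(1)}$ for such a prime $l$.

\medskip
[Case $\nu\neq1$]. For $\sigma\in H$ put $\gamma(\sigma):=\mathrm{tr}\,\mathrm{Ad}\,r_2(\sigma^e)-3$, and let $\Phi$ be induced from $(1-\nu)\gamma$. Let $F\in H$ be a Frobenius element at a prime $l\nmid2D\Delta_K$. By Lemma \ref{galois}(2), $r_q(F^e)$ has eigenvalues $\beta,\bar\beta$ with $\beta\bar\beta=l^e$, and
$$\gamma(F)=(\beta-\bar\beta)^2/l^e\leq0.$$
So no cancellation occurs in $\Phi(\Frob_l)$. By Lemma \ref{galois}(3) we have $(1-\nu)\gamma\neq0$, and hence $\Phi\ne0$.

For some $l$ satisfying (\ref{small}) there is therefore such an $F$ with $\nu(F)=-1$ and $\beta\neq\bar\beta$. For $p\mid D_{\nu}$ we have $\theta_p(F^e)=1$. So $D_{\nu}$ divides the non-zero integer $(\beta-\bar\beta)^2$, and $D_{\nu}\leq4l^e$.

\medskip
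[Case $\nu=1$]. For $p\mid D_{\nu}$, let $\varphi_p$ be the composition of $\theta_p$ with the transfer $\G_{\Q}\to H^{\mathrm{ab}}$. By Lemma \ref{galois}(1), $\varphi_p^{d!}$ is unramified outside $p$. Its order divides $\gcd(p+1,p(p-1))$, so $\varphi_p^e=1$. Thus
\begin{equation}\label{transfer}
\prod_{i=1}^t\theta_p(\tau_i^{-1}\sigma\tau_i)^e=1\qquad(\sigma\in\G_{K'}).
\end{equation}
Let $z_i^{\pm1}$ be the ratios of the eigenvalues of $r_2(\tau_i^{-1}\sigma^e\tau_i)$, and put
$$P(\sigma):=\prod_{s\in\{\pm1\}^t}(1-z_1^{s_1}\cdots z_t^{s_t}).$$
This virtual character of $\G_{K'}$ is invariant under conjugation by $\G_{\Q}$, and it is non-zero by Lemma \ref{galois}(3). Let $\Phi$ be induced from $P$. We obtain a prime $l$ satisfying (\ref{small}), split completely in $K'$, with $P(\Frob_l)\neq0$. By Lemma \ref{galois}(2), this is an element of $\Z[1/l]$ with numerator $\ll l^{O(1)}$. By (\ref{transfer}), $D_{\nu}$ divides the numerator.

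\medskip
Multiplying over $\nu$, we get $D\ll(\log|D\Delta_K|)^{O(1)}$. This implies Theorem \ref{main2}(1).\qed

\section{Heights and Hecke curves}\label{sec:heights}

In the rest of the article $D$ is large. The Jacobian $J$ is isogenous to the new part of $J_0(D)$. By Ribet \cite{R}, all its endomorphisms are defined over $\Q$, and
$$\TT:=\mathrm{End}(J)\otimes\R=\prod_f\R.$$
We use the following notation.
\begin{itemize}
\item $(T,T'):=\sum_fT_fT'_f$, $\ \|T\|:=(T,T)^{1/2}$, $\ \|T\|_{\infty}:=\max_f|T_f|$, for $T,T'\in\TT$,
\item $\pr{\ ,\ }$, $|\ |$: the N\'eron--Tate pairing on $J(\Qb)\otimes\R$, normalized over $\Q$, and its norm,
\item $\xi$: the canonical class of $M$ divided by $2g-2$,
\item $\ob$: the dualizing sheaf of the semistable model of $M$, with the Petersson metric,
\item $h(x)$: the height of $x\in M(\Qb)$ with respect to $\ob$.
\end{itemize}
We also write $x$ for the vector $x-\xi$, and $x_f$ for its $f$-component. Then $\pr{Tx,y}=\sum_fT_f\pr{x_f,y_f}$. The Kodaira--Spencer isomorphism \cite{Y3} and the modular height formula \cite[Theorem 1.1]{Y2}, which over $\Q$ is due to Kudla, Rapoport and Yang, give
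\begin{equation}\label{KS}
h(x)=h_{\mathrm{Fal}}(A_x)+\tfrac12\log D+O(1)\geq0,\qquad \ob^2=O(g\log D).
\end{equation}

For $x\neq y$, let $i(x,y)$ be the sum of two non-negative terms. The first is the normalized intersection number of $x,y$ at the finite places, on the minimal regular model over $\Q(x,y)$. The second is the average of $\log^+(1/\mathrm{dist}(x,y))$ over the complex embeddings of $\Q(x,y)$, for the hyperbolic distance. Put $i(x,x):=-h(x)$.

\begin{lem}\label{pairing}
There is a positive semidefinite kernel $\Gamma(x,y)=O(g\log D)$ such that
$$\pr{x,y}=\frac{h(x)+h(y)}{2g-2}-i(x,y)-\Gamma(x,y)+O(1)$$
for all $x,y\in M(\Qb)$. In particular $|x|^2\leq2h(x)+O(1)$, and $|x|^2=(1+o(1))h(x)$ when $h(x)\geq D^{1+\eps}/2$.
\end{lem}

\begin{proof}
Put $\bar\xi:=(\ob-c)/(2g-2)$, where the constant $c=O(\log D)$ is chosen so that $\bar\xi^2=0$. Extend $x$ to an adelic divisor $\bar x$ with the same curvature measures as $\bar\xi$, using Green functions of mean zero \cite{Z1}. The Hodge index formula gives
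$$\pr{x,y}=-(\bar x-\bar\xi)\cdot(\bar y-\bar\xi)=\frac{h(x)+h(y)-2c}{2g-2}-\bar x\cdot\bar y.$$
At a prime $p\mid D$, the local term of $\bar x\cdot\bar y$ is the intersection number plus $\log p$ times the Green function of the dual graph. This Green function is positive semidefinite. It is bounded by the total length of the graph, which is $O(g)$. These terms, averaged over the places above $p$, make up $\Gamma$.

At infinity, the Green function is $2\pi\int_0^{\infty}(k_t-1/\mathrm{vol}\,M(\C))\,dt$, where $k_t$ is the heat kernel. The lower bounds for the injectivity radius and for $\lambda_1$ show that $t\leq1$ contributes $\log^+(1/\mathrm{dist})+O(1)$, and that $t\geq1$ contributes $O(1)$. For $x=y$ one uses the adjunction formula in addition.
\end{proof}

Let $\Th$ be the nef adelic $\Q$-line bundle on $M$ with height function $|x|^2/2$, pulled back from a symmetric theta bundle with its canonical metrics. Its class is $g\xi$. We use Zhang's inequalities on successive minima \cite{Z2}. With (\ref{KS}), they show that the essential minimum of $h$ is $O(\log D)$. By Lemma \ref{pairing} the same holds for $|x|^2/2$, and a second application gives
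\begin{equation}\label{theta}
\Th^2\ll g\log D.
\end{equation}

A \textit{Hecke curve} is the image in $M\times M$ of the graph of an element of $B^{\times}$ of positive norm. These curves $C=C_{m,n}$ are indexed by $m\mid D$ and by $n$ prime to $D$. The curve $C$ is symmetric, and its normalization is \'etale of degree $\psi(C)=n\prod_{l\mid n}(1+1/l)$ over both factors. It acts on $J$ by the element of $\TT$, also written $C$, with
\begin{equation}\label{eigen}
C_f=a_m(f)\sum_{j^2\mid n}\mu(j)\,a_{n/j^2}(f),\qquad|C_f|\leq\psi(C).
\end{equation}
The diagonal $C_{1,1}$ acts by $1$. A pair of non-CM points lies on at most one Hecke curve, and on only one branch of it.

\begin{lem}\label{hecke}
\begin{enumerate}[\upshape (1)]
\item For Hecke curves $C,C'$ with $\psi(C),\psi(C')\leq D$, we have
$$(C,C')=g\,\psi(C)\,\delta_{C,C'}+O\bigl(D^{1/2+o(1)}\psi(C)\psi(C')\bigr).$$
\item Let $C\subset M\times M$ be an irreducible curve over $\Qb$ which is not a fibre. If one of its projections has degree $\leq\sqrt D$, then $C$ is a Hecke curve.
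\end{enumerate}
\end{lem}

\begin{proof}
(1) For $C''=C_{m,n}\neq C_{1,1}$, the Lefschetz formula says that $2\psi(C'')-2(C'',1)$ is the number of fixed points of $C''$. They come from elements of $\cO$ of norm $mn$ and trace $s$, where $m\mid s$ and $s^2<4mn$. By Eichler's count of optimal embeddings, each $s$ gives $\ll2^{\omega(D)}(mn)^{1/2}D^{o(1)}$ points if $n\leq D^2$. Hence $(C'',1)\ll D^{1/2+o(1)}\psi(C'')$. Now $C\circ C'$ is a sum of Hecke curves of total degree $\psi(C)\psi(C')$, in which the diagonal occurs $\psi(C)\delta_{C,C'}$ times.

(2) We adapt an argument used for automorphisms by Kenku and Momose \cite{KM}. We may assume that the divisors $C(z)$, $z\in M$, have degree $\leq\sqrt D$. Take a prime $l\nmid D$ with $l\ll\log D$, and put $T_l:=C_{1,l}$. Since $\TT$ is commutative, the divisors
$$T_lC(z)+CT_l(z')\quad\text{and}\quad CT_l(z)+T_lC(z')$$
are linearly equivalent. Their degree is smaller than the gonality, so they are equal. Letting $z$ vary, we get $T_l\circ C=C\circ T_l$ as correspondences.

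Let $\Sigma(C)\subset M(\C)$ be the finite set of points over which some analytic branch of $C$ is not the graph of a holomorphic function. Since $T_l$ is \'etale, we have $\Sigma(T_l\circ C)=\Sigma(C)$ and $\Sigma(C\circ T_l)=T_l\Sigma(C)$. All orbits of $T_l$ are infinite, so $\Sigma(C)=\emptyset$. The same holds for the transpose of $C$. Therefore $C$ is the image of the graph of an automorphism of the upper half plane. This automorphism commensurates the uniformizing group, so it comes from $B^{\times}$.
\end{proof}

\section{A Vojta inequality}\label{sec:vojta}

This section is devoted to the following result. The degrees of $x,y$ are arbitrary in it.

\begin{prop}\label{vojta}
Let $x,y\in M(\Qb)$ satisfy $h(x),h(y)\geq D^{1+\eps}/2$ and $Q:=|x|/|y|\geq1$. Let $D^{-\eps/10}\leq\eta\leq1$. Let $T\in\TT$ satisfy
\begin{enumerate}[\upshape (i)]
\item $\|T\|\leq2\sqrt g$ and $\|T\|_{\infty}\leq D^{\eps/10}$, and
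\item $(T,C)\leq\eta gQ/8$ for every Hecke curve $C$ with $\psi(C)\leq(32/\eta)^2$.
\end{enumerate}
Then $\pr{Tx,y}\leq O(\eta|x||y|)$.
\end{prop}

We need two lemmas. The first uses the polynomial method for spherical codes \cite{DGS} and the passage to a smaller sphere, as in \cite{Si}.

\begin{lem}\label{packing}
Let $U$ be a real quadratic space of signature $(1,k)$ with $k\leq4$, and let $e\in U$ satisfy $e^2=1$. Let $(c_i,u_i)$ be a family with $c_i\in U$ and $u_i$ a unit vector in $\R^N$. Put $\sigma_i:=e\cdot c_i$. Suppose that
\begin{enumerate}[\upshape (a)]
\item $(u_i,u_j)\leq c_i\cdot c_j$ for $i\neq j$,
\item $\sigma_i\geq N^{-1/5}$ for all $i$, and
\item $c_i^2\geq-N$ whenever $\sigma_i\leq1$.
\end{enumerate}
Then a random unit vector $z\in\R^N$ satisfies $(z,u_i)\leq(1+N^{-2})\sigma_i$ for all $i$, with a probability that tends to $1$ as $N\to\infty$, uniformly in the family.
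\end{lem}

\begin{proof}
Put $s:=(2N)^{-1/2}$. First, consider $n$ unit vectors in $\R^N$ whose inner products $t_{ij}$ are $\leq s$ for $i\neq j$. We have $\sum_{i,j}t_{ij}^3\geq0$ and $\sum_{i,j}t_{ij}^2\geq n^2/N$. The polynomial
$$(t-s)(t+2s)^2=t^3+3st^2-4s^3$$
is $\leq0$ for $t\leq s$. Summing it over all $t_{ij}$ gives $n^2s/N\leq n(1+3s)$. Hence
\begin{equation}\label{delsarte}
n\leq4N^{3/2}.
\end{equation}

Only the indices with $\sigma_i\leq1$ matter. By (c), their vectors $c_i$ lie in a ball of radius $O(\sqrt N)$, for the Euclidean norm on $U$ defined by $e$. Divide this ball into $N^{O(1)}$ cells of diameter $N^{-10}$, and consider the indices of one cell. Put $\rho:=(1+N^{-2})\inf\sigma_i$. Since $c_i^2\leq\sigma_i^2$, conditions (a) and (b) give $(u_i,u_j)\leq\rho^2$ for $i\neq j$. It suffices to bound the total measure of the caps $(z,u_i)>\rho$. We may assume $\rho<1$.

Define $\rho'>0$ by $1-\rho^2=(1-s)(1-\rho'^2)$. Since $\rho^2\geq2s$, we have $\rho'\geq\rho^2$. Suppose that $b=(z,u_i)$ and $b'=(z,u_j)$ lie in $[\rho',1)$. The normalized projections of $u_i,u_j$ to $z^{\perp}$ have inner product at most
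$$\frac{\rho^2-bb'}{\sqrt{(1-b^2)(1-b'^2)}}\leq\frac{\rho^2-\rho'^2}{1-\rho'^2}=s.$$
Indeed, the derivative of the left side in $b$ has the sign of $\rho^2b-b'\leq0$, and similarly for $b'$. By (\ref{delsarte}), almost every $z$ lies in at most $4N^{3/2}$ of the caps $(z,u_i)\geq\rho'$. So the sum of their measures is at most $4N^{3/2}$.

The measure of the cap $(z,u)>\rho$ is proportional to $\int_0^{\sqrt{1-\rho^2}}t^{N-2}(1-t^2)^{-1/2}dt$. Rescaling $t$ shows that it is at most $(1-s)^{(N-1)/2}$ times the measure for $\rho'$. Summing over all cells, the excluded set has measure at most $N^{O(1)}(1-s)^{(N-1)/2}$. This tends to $0$.
\end{proof}

Let $F_1,F_2$ be the classes of the fibres of the two projections of $M\times M$. Then
$$\mathrm{NS}(M\times M)\otimes\R=\R F_1\oplus\R F_2\oplus\TT.$$
We write $[T]$ for the class of $T\in\TT$. It is orthogonal to $F_1,F_2$, and $[T]\cdot[T']=-2(T,T')$. For rational $T$, let $\Tb$ be the adelic $\Q$-line bundle of class $[T]$ with height function $-\pr{Tx,y}$, pulled back from the Poincar\'e bundle. Let $\Th_1,\Th_2$ be the two pull-backs of $\Th$.

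\begin{lem}\label{section}
Let $\Lb=\alpha_1\Th_1+\alpha_2\Th_2+\Tb$, with $\alpha_1,\alpha_2\in\Q_{>0}$ and $\|T\|_{\infty}\leq\Lambda\in\Q_{>0}$. Suppose that the underlying class $L$ is nef and $L^2>0$. Then some multiple $nL$ has a non-zero section of norm $\leq1$ at the finite places and $\leq\exp(nc)$ at infinity, where
$$c\ll\bigl((\alpha_1+\alpha_2)\Lambda^2+\Lambda^3\bigr)\frac{g\log D}{L^2}.$$
\end{lem}

\begin{proof}
We first bound $\Lb^3$ from below. The bundle $\Tb$ has degree zero on the fibres, so $\Th_i^2\Tb=0$. The Hodge index formula on the fibres gives
$$\Th_1\Th_2\Tb=0,\qquad\Th_i\Tb^2=-2\,\Th\cdot\Th_T\geq-2\Lambda^2\Th^2.$$
The first equality holds because $\Th$ has class $g\xi$. In the second, $\Th_T$ is the canonical bundle with height function $|Tx|^2/2$, and we used that $\Lambda^2\Th-\Th_T$ is nef.

To bound $\Tb^3$, we may assume $\Lambda=1$ by homogeneity. Put $\overline S:=\Th_1+\Th_2$ and $b:=\|T\|^2/g^2\leq1$. Then $\overline S-\Tb$ is nef. Its class is big and orthogonal to that of $\Tb-b\overline S$. The arithmetic Hodge index theorem \cite{YZ} gives $(\Tb-b\overline S)^2(\overline S-\Tb)\leq0$, that is,
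$$\Tb^3\geq(1+2b)\,\Tb^2\overline S+b^2\overline S^3\geq-12\,\Th^2.$$
The remaining terms of $\Lb^3$ are non-negative. So for general $\Lambda$,
\begin{equation}\label{cube}
\Lb^3\geq-\bigl(6(\alpha_1+\alpha_2)\Lambda^2+12\Lambda^3\bigr)\Th^2.
\end{equation}

The metrics of $\Lb$ need not be semipositive, so we must compare $\Lb^3$ with the arithmetic volume. Put $\lambda:=\Lambda^2/\alpha_2$ and $\Ab:=\lambda\Th_1$. Then $\Lb+\Ab$ is nef, since it comes from a positive quadratic form on $J\times J$. For $0\leq t\leq1$ put $\Lb_t:=\Lb+t\Ab+c_0$, where adding a constant $c_0$ raises all heights by $c_0$. Choose $c_0\geq\lambda\Th^2/g$ so large that $\Lb_t^3\geq1$ for all $t$.

Suppose that $\Lb_t$ is big. By arithmetic Fujita approximation \cite{Mor}, on a birational model we can write $\Lb_t=\Pb+\Eb$, with $\Pb$ nef, $\Eb$ effective, and $\Pb^3$ arbitrarily close to $\vol(\Lb_t)$. Since $\Pb$, $\Ab$ and $\Lb+\Ab$ are nef,
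\begin{align*}
\Lb_t^2\Ab-\Pb^2\Ab=\Eb\,\Ab\,(\Lb_t+\Pb)&\geq\Eb\,\Ab\,\bigl(c_0-(1-t)\Ab\bigr)\\
&=\lambda\bigl(c_0g-(1-t)\lambda\Th^2\bigr)(E\cdot F_1)\geq0.
\end{align*}
Yuan's inequality \cite{Y1} states that $\vol(\Pb-s\Ab)\geq\Pb^3-3s\Pb^2\Ab$ for $s>0$. It follows that
$$\vol(\Lb_{t-s})\geq\vol(\Lb_t)-3s\Lb_t^2\Ab=\vol(\Lb_t)-\Lb_t^3+\Lb_{t-s}^3+O_{\Lb}(s^2).$$
We start from $\vol(\Lb_1)=\Lb_1^3$ and descend in $1/s$ steps. For small $s$, bigness is preserved at every step. Letting $s\to0$ gives $\vol(\Lb+c_0)\geq\Lb^3+3c_0L^2$.

Lowering the constant from $c_0$ to $c$ lowers the arithmetic volume by at most $3(c_0-c)\mathrm{vol}(L)$. Here $\mathrm{vol}(L)=L^2$, because $L$ is nef. Thus $\Lb+c$ is big as soon as $\Lb^3+3cL^2>0$. We conclude by (\ref{cube}) and (\ref{theta}).
\end{proof}

\noindent
\textit{Proof of Proposition \ref{vojta}}.\ \
Put $w_1:=\lceil h(x)\rceil$ and $w_2:=\lceil h(y)\rceil$. Let $v$ be the order of vanishing at $(x,y)$ in which local parameters at $x,y$ have weights $w_1,w_2$. For an effective divisor $C$ put $m(C):=v(C)/\sqrt{w_1w_2}$. Distinct irreducible curves satisfy
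\begin{equation}\label{bezout}
C\cdot C'\geq m(C)\,m(C').
\end{equation}
Indeed, extracting roots of orders $w_1,w_2$ of the two parameters turns $v$ into the usual multiplicity, and multiplies local intersection numbers by $w_1w_2$.

Adjoin to $\mathrm{NS}\otimes\R$ an orthogonal vector $E$ with $E^2=-1$, and put $\widetilde C:=C-m(C)E$. Let
$$a_1:=\frac{256}{\eta Q},\qquad a_2:=\eta gQ,\qquad e_0:=a_1F_1+a_2F_2+[T]-\eta E.$$
Then $500g\leq e_0^2\leq512g$.

\medskip
\textit{Step 1: curves.} The fibres $\{x\}\times M$ and $M\times\{y\}$ have $m\leq2Q$ and $m\leq2/Q$ respectively. So $e_0\cdot\widetilde C\geq0$ for every fibre $C$.

Let $C$ be any other irreducible curve, with projections of degrees $d_1,d_2$. Its class is $d_2F_1+d_1F_2+[t]$ for some $t\in\TT$. Put $d_0:=\min(d_1,d_2)$ and $s:=a_1d_1+a_2d_2$. Then
$$s\geq32\sqrt{gd_1d_2},\qquad s\geq\eta gQd_0.$$
Intersecting $C$ with the two fibres through $(x,y)$ gives $v(C)\leq\min(w_1d_2,w_2d_1)$. Hence $m(C)\leq\sqrt{d_1d_2}\leq s/32$. The adjunction and Hurwitz formulas give $C^2\geq-(2g-2)d_0$. Since $C^2=2d_1d_2-2\|t\|^2$, we obtain
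\begin{equation}\label{tnorm}
\|t\|\leq\sqrt{d_1d_2}+\sqrt{gd_0}\leq\frac{2s}{\eta\sqrt g}.
\end{equation}
If $d_0>(32/\eta)^2$, then $2(T,t)\leq4\sqrt{gd_1d_2}+4g\sqrt{d_0}\leq s/4$. Otherwise $C$ is a Hecke curve by Lemma \ref{hecke}(2), and (ii) gives $2(T,t)\leq s/4$ again. In both cases
\begin{equation}\label{positive}
e_0\cdot\widetilde C\geq s/2.
\end{equation}

\textit{Step 2: the perturbation.} Let $V\subset\TT$ be the orthogonal complement of the two vectors $T$ and $(\pr{x_f,y_f})_f$. Its dimension $N$ is at least $g-2$. Let $U$ be the orthogonal complement of $V$ in $(\mathrm{NS}\otimes\R)\oplus\R E$, and put $e:=e_0/\sqrt{e_0^2}\in U$. Subscripts $U,V$ denote projections. To each curve $C$ with $t_V\neq0$ attach
$$c_C:=\frac{\widetilde C_U}{\sqrt2\,\|t_V\|},\qquad u_C:=\frac{t_V}{\|t_V\|}.$$
We check the hypotheses of Lemma \ref{packing}. Condition (a) is (\ref{bezout}). By (\ref{positive}) and (\ref{tnorm}),
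$$\sigma_C\geq\frac{s}{64\sqrt g\,\|t_V\|}\geq\frac{\eta}{128}\cdot\frac{\|t\|}{\|t_V\|}.$$
This gives (b). It also gives (c), because $c_C^2\geq-\|t\|^2/\|t_V\|^2$.

So there is a unit vector $z\in V$ satisfying the conclusion of Lemma \ref{packing}. We may also require $\|z\|_{\infty}\leq g^{-1/2}\log g$, since this holds with probability $1-o(1)$. Define $\kappa>0$ by $2\kappa^2=e_0^2/(1+N^{-2})^2$, and put
$$T':=T+\kappa z,\qquad L:=a_1F_1+a_2F_2+[T'].$$
For $t_V\neq0$ we have
$$(L-\eta E)\cdot\widetilde C=2\kappa\|t_V\|\bigl((1+N^{-2})\sigma_C-(z,u_C)\bigr)\geq0.$$
For the other curves, $(L-\eta E)\cdot\widetilde C=e_0\cdot\widetilde C\geq0$. Moreover $L^2-\eta^2=e_0^2-2\kappa^2$ is positive and $O(1/g)$. Therefore
\begin{equation}\label{nef}
L\cdot C\geq\eta\,m(C)\ \text{ for all effective $C$},\qquad\eta^2<L^2<2\eta^2.
\end{equation}
Also $\|T'\|_{\infty}\ll D^{\eps/10}$ and $\pr{T'x,y}=\pr{Tx,y}$. By adding a sufficiently small ample class to $L$, we make $a_1,a_2,T'$ rational. This preserves (\ref{nef}), and changes $\pr{T'x,y}$ by at most $1$.

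\medskip
\textit{Step 3: the product formula.} Apply Lemma \ref{section} to $T'$ and $\alpha_i=a_i/g$. We get a section $\phi$ of $nL$ with
$$c\ll\bigl(\eta QD^{2\eps/10}+D^{3\eps/10}\bigr)\eta^{-2}g\log D\ll\eta Q|y|^2=\eta|x||y|.$$
Applying (\ref{nef}) to the divisor of $\phi$, we find
$$v(\phi)\leq2n\eta\sqrt{w_1w_2}\ll n\eta|x||y|.$$
Take a non-zero Taylor coefficient of $\phi$ at $(x,y)$, of bidegree $(i,j)$ with $w_1i+w_2j=v(\phi)$. As its weight is minimal, it is a well-defined element of the fibre of $L^{\otimes n}\otimes(\omega^{\otimes i}\boxtimes\omega^{\otimes j})$ at $(x,y)$. We bound its norm at each place by Cauchy's inequality.

At a finite place, use the residue discs of $x,y$ in the minimal regular model over $\Q(x,y)$. They lie in the smooth locus, which maps to the N\'eron model of $J$. So on their product $\Lb$ has a trivialization of constant norm, and the coefficient has norm $\leq1$.

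At an infinite place, use hyperbolic discs of a fixed radius, less than half the injectivity radius. For an orthonormal basis $(\omega_k)$ of holomorphic differentials, Bessel's inequality gives $\sum_k|\int_x^z\omega_k|^2\ll1$ on such a disc. In a suitable trivialization, the logarithm of the metric of $\Lb$ is a hermitian form in these integrals. It is therefore $O(\alpha_1+\alpha_2+\|T'\|_{\infty})$, which is $O(\eta|x||y|)$. So the logarithm of the norm of the coefficient is at most $O(n\eta|x||y|+i+j)$.

The product formula now gives
$$n\,h_{\Lb}(x,y)+i\,h(x)+j\,h(y)\geq-O(n\eta|x||y|+i+j).$$
By the bound for $v(\phi)$, we conclude that $h_{\Lb}(x,y)\geq-O(\eta|x||y|)$. On the other hand,
$$h_{\Lb}(x,y)=\tfrac12\alpha_1|x|^2+\tfrac12\alpha_2|y|^2-\pr{T'x,y}=O(\eta|x||y|)-\pr{Tx,y}.$$
This proves the proposition.\qed

\section{The case where the height is large}\label{sec:large}

In this section, let
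\begin{itemize}
\item $\eta:=D^{-\eps/100}$ and $\Psi:=(32/\eta)^2$,
\item $\cC$: the set of Hecke curves with $\psi(C)\leq\Psi$,
\item $\cF$: the set of $f$ such that $L(f,s)$ has a simple zero at $s=1$.
\end{itemize}
Then $\sum_{C\in\cC}\psi(C)\leq2^{\omega(D)}\Psi^2\leq D^{\eps/20}$. By (\ref{KS}), the following statement implies Theorem \ref{main3}(1).

\begin{prop}\label{large}
Let $x,y$ have degree $\leq d$, and suppose $h(x),h(y)\geq D^{1+\eps}$. Then $(x,y')$ lies on a curve in $\cC$ for some conjugate $y'$ of $y$.
\end{prop}

We begin with three lemmas.

\begin{lem}\label{orth}
If $x\neq y$ and $h(x),h(y)\geq D^{1+\eps}/2$, then $|\pr{x,y}|\ll D^{-\eps/10}|x||y|$.
\end{lem}

\begin{proof}
We may assume $Q=|x|/|y|\geq1$. We use Proposition \ref{vojta} with the parameter $D^{-\eps/10}$. By Lemma \ref{hecke}(1), it applies to $T=-1$, and this gives the lower bound. If $Q\geq8D^{\eps/10}$, it also applies to $T=1$. Otherwise the upper bound follows from Lemma \ref{pairing}, which gives $\pr{x,y}\leq O(Q|x||y|/g+g\log D)$.
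\end{proof}

For non-CM points $x,y$, define $\rho(x,y)\in\TT$ to be $C/\psi(C)$ if $(x,y)$ lies on $C\in\cC$, and $0$ if there is no such curve.

\begin{lem}\label{flat}
If $x,y$ are non-CM and $h(x),h(y)\geq D^{1+\eps}$, then
$$\sum_f\Bigl|\pr{x_f,y_f}-\frac{|y|^2}{g}\rho(x,y)_f\Bigr|\ll\eta|x||y|.$$
\end{lem}

\begin{proof}
Let $\|T\|_{\infty}\leq1$. Put
$$b_C:=\frac{(T,C)}{g\,\psi(C)},\qquad T':=T-\sum_{C\in\cC}b_CC.$$
Then $|b_C|\leq1$, so $\|T'\|_{\infty}\leq D^{\eps/10}$. Lemma \ref{hecke}(1) gives $|(T',C)|\leq D^{2/3}$ for $C\in\cC$. Hence
$$\|T'\|^2=(T',T)-\sum_{C\in\cC}b_C(T',C)\leq\sqrt g\,\|T'\|+g,$$
and $\|T'\|\leq2\sqrt g$. Applying Proposition \ref{vojta} to $\pm T'$, we get $|\pr{T'x,y}|\ll\eta|x||y|$.

Next, $\pr{Cx,y}=\sum_{z\in C(x)}\pr{z,y}$. For these points $h(z)=h(x)+O(\log D)$, by (\ref{KS}) and the behaviour of the Faltings height under isogeny. By Lemma \ref{orth}, the terms with $z\neq y$, summed over all $C\in\cC$, contribute $O(D^{-\eps/20}|x||y|)$. Therefore
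$$\pr{Tx,y}=\frac{|y|^2}{g}(T,\rho(x,y))+O(\eta|x||y|).$$
The lemma follows by choosing the signs $T_f=\pm1$ suitably.
\end{proof}

\begin{lem}\label{moment}
Let each of $\rho,\rho'\in\TT$ be a sum of at most $d^2$ terms $C/\psi(C)$ with $C\in\cC$, at least one of the terms being $1$. Then
$$\sum_{f\in\cF}\min(|\rho_f|,|\rho'_f|)\geq D^{1-o(1)}.$$
\end{lem}

\begin{proof}
We use the Petersson formula for newforms \cite[Corollary 2.10]{ILS}. It provides positive weights $w_f$, with $w_f\leq D^{o(1)}$ by \cite{HL}, such that
\begin{equation}\label{petersson}
\sum_fw_f\,a_u(f)a_b(f)=\frac{\varphi(D)}{12}\,\delta_{ub,1}+O_{\delta}\bigl((uD)^{\delta}u^{3/4}b^{1/4}\bigr)
\end{equation}
for $u$ prime to $D$, $b\mid D$ and any $\delta>0$. We have $a_p(f)=\pm1$ for $p\mid D$. Since $\omega(D)$ is even, the root number of $f$ is $-a_D(f)$. Put
$$\mathcal L_f:=(1+a_D(f))\sum_{k\geq1}\frac{a_k(f)}{k}\,W(k),\qquad W(k):=\int_{2\pi k/\sqrt D}^{\infty}e^{-t}\frac{dt}{t}.$$
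This equals $L'(f,1)$ if the root number is $-1$, and $0$ otherwise. So $\mathcal L_f\neq0$ exactly when $f\in\cF$.

Let $m\mid D$, and let $n\leq\Psi^2$ be prime to $D$. Write $k=k_1k'$, where $k_1$ is composed of primes dividing $D$ and $k'$ is prime to $D$. The Hecke relations and (\ref{petersson}) produce a main term only for $k'=n$, and give
$$\sum_fw_f\mathcal L_f\,a_m(f)a_n(f)=\frac{\varphi(D)}{12}\sum_{k_1}\frac{W(k_1n)}{k_1}+O(D^{5/8+o(1)}n).$$
Here $k_1$ is restricted so that $k_1m$ or $k_1mD$ is a square. Thus $\sum1/k_1\ll1$.

Now insert (\ref{eigen}). The sum $\sum_{j^2\mid n}\mu(j)W(k_1n/j^2)$ is positive if $n$ is squarefree. Otherwise $\sum_{j^2\mid n}\mu(j)=0$, and the sum is $O(n)$ because $|W(k)-W(k')|\leq|\log(k/k')|$. Hence
$$\sum_fw_f\mathcal L_f\frac{C_f}{\psi(C)}\geq-O(\varphi(D))\quad\text{if }\psi(C)\leq\Psi^2,\qquad\sum_fw_f\mathcal L_f\gg\varphi(D)\log D.$$
The product $\rho\rho'$ is a combination of such elements $C/\psi(C)$. The coefficients are non-negative with sum $\leq d^4$, and the coefficient of $1$ is at least $1$. So
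$$\sum_fw_f\mathcal L_f\,\rho_f\rho'_f\gg\varphi(D)\log D.$$
Expanding the square and using (\ref{petersson}) also gives $\sum_fw_f\mathcal L_f^2\leq D^{1+o(1)}$. By the Cauchy--Schwarz inequality, $\sum_{f\in\cF}(\rho_f\rho'_f)^2\geq D^{1-o(1)}$. Since $|\rho_f|,|\rho'_f|\leq d^2$, the lemma follows.
\end{proof}

\noindent
\textit{Proof of Proposition \ref{large}}.\ \
A CM point of degree $\leq d$ has CM by an order of class number $\leq d$, so its Faltings height is bounded. Thus $x,y$ are non-CM.

Let $Z,Z'\in J(\Q)\otimes\R$ be the sums of the conjugates of $x,y$ respectively. Let $\rho$ be the sum of $\rho(x',x'')$ over all pairs of conjugates of $x$, and define $\rho'$ from $y$ in the same way. Lemma \ref{flat} gives
$$\sum_f\Bigl|\frac{|Z_f|^2}{|x|^2}-\frac{\rho_f}{g}\Bigr|\ll\eta,\qquad\sum_f\Bigl|\frac{|Z'_f|^2}{|y|^2}-\frac{\rho'_f}{g}\Bigr|\ll\eta.$$
These bounds remain true with $|\rho_f|,|\rho'_f|$ in place of $\rho_f,\rho'_f$.

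For $f\in\cF$, the $f$-component of $J(\Q)\otimes\R$ has dimension one, by Gross--Zagier \cite{GZ} and Kolyvagin--Logachev \cite{KL}. So $|\pr{Z_f,Z'_f}|=|Z_f||Z'_f|$. By Lemma \ref{moment},
$$\sum_{f\in\cF}\frac{|\pr{Z_f,Z'_f}|}{|x||y|}\geq\sum_{f\in\cF}\min\Bigl(\frac{|Z_f|^2}{|x|^2},\frac{|Z'_f|^2}{|y|^2}\Bigr)\geq D^{-o(1)}-O(\eta).$$
If the proposition failed, we would have $\rho(x',y')=0$ for all conjugates $x',y'$. By Lemma \ref{flat}, the left side would be $O(\eta)$. This is impossible for large $D$.\qed

\section{The case where the height is small}\label{sec:small}

The remaining points are counted by a packing argument on $M(\C)$. It succeeds because the bound $D^{1+\eps}$ exceeds the genus by only a small power of $D$.

\begin{prop}\label{count}
Let $H_0:=D^{1+\eps}$. The number of points of degree $\leq d$ with $h(x)\leq H_0$ is at most $\exp(D^{\eps+o(1)})$.
\end{prop}

\begin{proof}
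Let $x_1,\dots,x_k$ be distinct such points, lying in a disc of diameter $\exp(-r)$ in $M(\C)$. Since $\Q(x_a,x_b)$ has degree $\leq d^2$, we have $i(x_a,x_b)\geq r/d^2$ for $a\neq b$. The kernel $\Gamma$ is positive semidefinite, so Lemma \ref{pairing} gives
$$0\leq|x_1+\dots+x_k|^2\leq kH_0+k^2\Bigl(\frac{H_0}{g-1}+O(1)\Bigr)-\frac{k(k-1)r}{d^2}.$$
Take $r:=8d^2H_0/g$. Then $k\ll H_0$. The surface $M(\C)$ is covered by $O(g\exp(2r))$ such discs, and $r=D^{\eps+o(1)}$.
\end{proof}

By Proposition \ref{large}, at most $d\sum_{C\in\cC}\psi(C)\leq D$ points of degree $\leq d$ have $h(x)\geq H_0$. Adding the bound of Proposition \ref{count}, and replacing $\eps$ with $\eps/2$, we obtain Theorem \ref{main3}(2). In view of \S\ref{sec:exc}, the proofs of Theorems \ref{main} and \ref{main2} are also complete.

\end{document}
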